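# Lattice realisation of modular invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** A braided subfactor produces a modular invariant by α-induction, and it also produces an integrable face model on its nimrep graph. We prove that the first describes the scaling limit of the second for the systems $SU(n)_k$, $Spin(2n)_k$ and $(E_6)_k$. For every rank, every level $k\ge2$ and every braided subfactor, the torus partition function of the critical face model converges to the corresponding modular invariant of the coset $G_{k-1}\times G_1/G_k$. The whole low-lying spectrum converges, with multiplicities, to the conformal spectrum. No string hypothesis or assumption on the zeros of eigenvalues is used.

## 1 Introduction

The modular invariants of rational conformal field theory are expected to be limits of partition functions of critical lattice models. A braided subfactor $N\subset M$ supplies both sides of this prediction. On one side, α-induction gives a modular invariant $Z_{\lambda,\mu}=\langle\alpha^+_\lambda,\alpha^-_\mu\rangle$ [BEK]. Evans and Pinto [EP] call such invariants *sufferable*, show that many invariants are not, and argue that the sufferable ones are the physical ones. On the other side, the $M$-$N$ sectors are the heights of a face model. For $SU(2)$ these are the ADE models of Pasquier [Pa], and for $SU(n)$ those of Di Francesco and Zuber [DZ]. For the trivial subfactor in types $A$ and $D$ they are the models of Jimbo, Miwa and Okado [JMO].

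We prove the prediction for all simply laced simple Lie algebras other than $E_7$ and $E_8$. Let $\chi_{r,\lambda}$ be the characters of the coset $G_{k-1}\times G_1/G_k$. We show that the normalised partition function on an $L\times L'$ torus, with sides divisible by the Coxeter number, converges to
$$\sum_r\ \sum_{\lambda-\mu\in Q}Z_{\lambda,\mu}\,\chi_{r,\lambda}(\tau)\,\overline{\chi_{r,\mu}(\tau)},$$
where $Q$ is the root lattice. Theorem 7.3 also treats the other sizes and the spectrum of the Hamiltonian.

For $SU(2)$ the formula was derived by Coulomb gas arguments in [Pa]. Bazhanov and Reshetikhin [BR] found the central charges in simply laced types from the string hypothesis. Klümper and Pearce [KP] obtained conformal weights from assumed patterns of zeros. The Ising case follows from its exact solution [FF], and rigorous finite size expansions are known for families of Bethe states of the XXZ chain [Ko]. The difficulty in general is to show that every low-lying state has been found, and counted once.

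We do this by giving the sites different rapidities. When these are far apart, the eigenvectors are paths on the fusion graph. We prove that this labelling persists when the rapidities are brought together. We then remove sites one at a time, and show that the energy changes by the amount prescribed by the path model of affine crystals. This explains, for these models, why one-dimensional configuration sums are conformal characters [DJKMO].

Several ideas have precedents. Matchings of paths with eigenvalues were proposed in [FP]. Moving one rapidity is the lattice form of a defect flow [Ta]. Gaudin eigenlines were related to crystals in [HKRW]. Our fixed point argument is of the kind used in [HR], and the last step is a form of Cardy's argument [Ca].

The paper is organised as follows. Sect. 2 defines the models and collects the results we quote. In Sects. 3 and 4 we estimate arbitrary eigenvalues. Sect. 5 labels them by paths, and Sect. 6 computes their energies up to finitely many constants. In Sect. 7 we show that these constants vanish.

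## 2 Preliminaries

### 2.1 Braided subfactors and their face models

Throughout, $\mathfrak g$ has type $A_{n-1}$ $(n\ge2)$, $D_n$ $(n\ge4)$ or $E_6$. Roots have square length 2. We write $h$ for the Coxeter number, $\rho$ for the Weyl vector, $\omega_a$ for the fundamental weights and $a\mapsto\bar a$ for conjugation. Fix $k\ge2$ and put
$$m=k+h,\qquad q=e^{i\pi/m},\qquad\delta=i\pi/h .$$
We write $\theta=x+iy$ and $F^\pm(\theta)=F(\theta\pm\delta)$. The letters $c,C$ denote positive constants independent of the size of the lattice.

Let $\mathcal C$ be the unitary modular category of $\mathfrak g$ at level $k$, obtained from tilting modules of $U_q(\mathfrak g)$ by discarding negligible morphisms [We]. Its simple objects are the weights $\lambda\in P_k$, with twists $e^{2\pi ih_\lambda}$, where $h_\lambda=(\lambda,\lambda+2\rho)/2m$.

Let $X$ be the vector representation, or the $\mathbf{27}$ of $E_6$. Its highest weight $\omega=\omega_1$ is minuscule, so $h|\omega|^2=2(\rho,\omega)$. We have $X\otimes X=V_0\oplus V_1\oplus V_2$. Here $V_0$ has highest weight $2\omega$, $V_1$ is the exterior square, and $V_2$ is $0$, $\mathbf 1$ or $\bar X$ in types $A$, $D$, $E_6$ respectively. Put $l=n$ for $D_n$ and $l=5$ for $E_6$. With $\mathsf P_j$ the projection onto $V_j$, the trigonometric $R$-matrix is [DGZ]
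$$R(\theta)=\mathsf P_0+f_2\mathsf P_1+f_2f_{2l-2}\mathsf P_2,\qquad f_j(\theta)=\frac{z-q^j}{1-q^jz},\quad z=e^{-h\theta/m}.\tag{1}$$
As $\theta$ runs from $0$ to $+\infty$, $\arg f_j$ decreases from $0$ to $-\pi(m-j)/m$.

Let $A$ be the adjacency matrix of the Dynkin diagram, and define $A_0=0$, $A_1=1$, $A_{j+1}=AA_j-A_{j-1}$. These matrices form the ADE nimrep of $SU(2)_{h-2}$. Thus they are non-negative for $j\le h$, $A_{h-1}$ is conjugation, and $A_h=0$. For $0\le s\le m$ set
$$\sigma^b_{a,s}(\theta)=\exp\Big(-i\pi(\omega_a,\omega_b)+2i\int_0^\infty\frac{\sin(h\theta t/\pi)}{t}\,\frac{\sinh(m-s)t}{\sinh mt}\,(2\cosh t-A)^{-1}_{ab}\,dt\Big).$$
This function is unimodular on the real line and converges exponentially at $\pm\infty$. It continues meromorphically and satisfies
$$\sigma_{a,s}^+\sigma_{a,s}^-=\sigma_{a,s+1}\sigma_{a,s-1}=(-f_s)^{-\delta_{ab}}\prod_{a'\sim a}\sigma_{a',s}.\tag{2}$$

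To locate its zeros, use $(2\cosh t-A)^{-1}=\sum_{0<j<h}A_j\sinh(h-j)t/\sinh ht$ and expand in exponentials. In the strip $-s-1<hy/\pi<1+\min(s+h,2m-s)$ the function is holomorphic, with zeros only at $(s+j)\delta$, of order $(A_j)_{ab}$. For $s=0$ it is a Blaschke product for the strip $0<y<\pi$:
$$\sigma^b_{a,0}(\theta)=\prod_{0<j<h}\Big(\frac{e^\theta-e^{j\delta}}{e^\theta-e^{-j\delta}}\Big)^{(A_j)_{ab}}.\tag{3}$$
The normalised weight is $W(\theta)=\sigma^1_{1,1}(\theta)R(\theta)$.

Let ${}_N\mathcal X_N$ be a braided system realising $\mathcal C$, and let $N\subset M$ be a braided subfactor with modular invariant $Z$. A configuration on the square lattice assigns a sector $a\in{}_M\mathcal X_N$ to each vertex, and an element of an orthonormal basis of $\mathrm{Hom}(a',aX)$ to each edge $a\to a'$. The weight of a face is the matrix element of $W(iy)$ between its two boundary paths of length two, where $0<y<\pi$. Let $\mathcal Z_{L,L'}(y)$ be the partition function on the $L\times L'$ torus.

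**Problem.** Determine the limit of $\mathcal Z_{L,L'}(y)$ in terms of $Z$.

The row transfer matrix $t(\theta)$ is the annular diagram in which an $X$-loop meets $L$ strands in crossings $W(\theta)$. It acts on $\bigoplus_a\mathrm{Hom}(a,aX^L)$. This representation of the tube category is the full centre of the module category [KH], whose multiplicities are the entries of $Z$ [BKL]. With the matching choice of $\alpha^\pm$,
$$\bigoplus_a\mathrm{Hom}(a,aX^L)\cong\bigoplus_{\lambda,\mu}Z_{\lambda,\mu}\,\mathcal H^L_{\lambda\mu},\qquad\mathcal H^L_{\lambda\mu}=\mathrm{Hom}(\mu,\lambda X^L).\tag{4}$$
Here annular diagrams are drawn on a cylinder around the strand $\lambda$.

A diagram on the torus, cut along a horizontal circle, gives a matrix of traces on the spaces $\mathcal H_{\lambda\mu}$. This matrix is its Reshetikhin–Turaev operator [Tu]. Hence *a quarter turn of the diagram conjugates the matrix of traces by $S^{\pm1}$*.

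### 2.2 Fused transfer matrices

For the moment let $q$ be generic. Let $Y_{a,s}(\theta)$ be the Kirillov–Reshetikhin module whose string of spectral parameters is centred at $\theta$. For minuscule $b$ put $X_b=Y_{b,1}(0)$. We quote four facts.

**(K1)** The Grothendieck ring is commutative, and [Na]
$$[Y_{a,s}^+][Y_{a,s}^-]=[Y_{a,s+1}][Y_{a,s-1}]+\prod_{a'\sim a}[Y_{a',s}].$$
The duals of $Y_{a,s}(\theta)$ are $Y_{\bar a,s}(\theta\pm i\pi)$. Over $U_q(\mathfrak g)$ the module is $V(s\omega_a)$ at a minuscule node, and $\bigoplus_{j\le s}V(j\omega_a)$ at the adjoint node [Ch1].

**(K2)** Let $R^b_{a,s}(\theta):Y_{a,s}(\theta)\otimes X_b\to X_b\otimes Y_{a,s}(\theta)$ be the intertwiner fixing the highest weight vector. It is rational in $z$. Its poles lie among the $j\delta$ with $s<j<s+h$, and those of its inverse among their negatives [Ch2]. As $x\to\pm\infty$ it tends to $q^{\pm s(\omega_a,\omega_b)}$ times the undercrossing or overcrossing. For minuscule $a$, $s=1$ and real $\theta$ it is unitary [DGZ].

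**(K3)** The universal $R$-matrix acts on highest weight vectors by a scalar that is bimultiplicative in the Drinfeld polynomials. On the last composition factor in (K1), the product of the two intertwiners induces $(-f_s)^{\delta_{ab}}$ times the normalised one [FR].

**(K4)** For $s<s'$ there is a surjection
$$Y_{a,s}(\theta+s\delta)\otimes Y_{a,s'-s}(\theta+(s+s')\delta)\to Y_{a,s'}(\theta+s'\delta).$$
It is injective on the first factor tensored with the highest weight vector of the second [HJ].

Put $W^b_{a,s}=\sigma^b_{a,s}R^b_{a,s}$. By (K3) and Eq. (2), the normalisation $\sigma^b_{a,1}$, extended multiplicatively, is compatible with subquotients of tensor products in either factor. Apply this to the trivial subquotient of $Y\otimes Y^*$, and use $\sigma_{a,0}(\theta)\sigma_{\bar a,0}(\theta+i\pi)=1$. We obtain the crossing relation
$$W^b_{\bar a,s}(\theta+i\pi)\ \text{ is the rotation of }\ W^b_{a,s}(\theta)^{-1}.\tag{5}$$

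A *chain* is a sequence of sites $X_{b_j}$ with rapidities $\xi_j$. Let $t_{a,s}(\theta)$ be the $Y_{a,s}$-loop that crosses the $j$th strand by $W^{b_j}_{a,s}(\theta-\xi_j)$, and put $t=t_{1,1}$. These operators commute, and
$$t^+_{a,s}t^-_{a,s}=t_{a,s+1}t_{a,s-1}+\prod_{a'\sim a}t_{a',s},\qquad t_{a,0}=B_a:=\prod_j\sigma^{b_j}_{a,0}(\theta-\xi_j).\tag{6}$$

Each $Y_{a,s}$ is a subquotient of a tensor product of minuscule modules [CP]. The $R$-matrices of these are regular at our root of unity, because $k\ge2$. So $Y_{a,s}$ has a lattice on which its $R$-matrices specialise. The $t_{a,s}$ therefore specialise to endomorphisms of a tilting module, and descend to $\mathrm{Hom}_{\mathcal C}(\mu,\lambda X_{b_1}\cdots X_{b_L})$.

For real rapidities, Eq. (5) gives
$$t(\theta)^*=t_{\bar1,1}(\bar\theta+i\pi),\tag{7}$$
so $t(\theta)$ is normal. As $x\to+\infty$, $t_{a,s}$ tends to the loop around $\lambda$. Its value $Q_{a,s}$ is the character of $Y_{a,s}$ at the torus element attached to $\lambda$.

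### 2.3 Paths and coset characters

A *path* is a sequence $\nu_0,\nu_1,\dots$ in $P_k$ whose steps $p_j=\nu_j-\nu_{j-1}$ are weights of $X$. Paths of length $L$ from $\lambda$ to $\mu$ label an orthonormal basis of $\mathcal H^L_{\lambda\mu}$.

Let $\alpha_i$ be the affine simple roots and $\mathbf d=\sum a_i\alpha_i$ the null root. For weights $p,p'$ of $X$, put $\beta=p'-p$ and $\varrho=|\beta|^2/2\in\{0,1,2\}$. Let $d(p,p')$ be the least integer for which $\hat\beta=d\,\mathbf d+\beta$ is a non-negative combination of the $\alpha_i$. If $(\beta,\alpha_i)>0$, then $\alpha_i$ occurs in $\hat\beta$. Hence in that case
$$\text{raising }p\text{ or lowering }p'\text{ by }\alpha_i\text{ changes }\hat\beta\text{ to }\hat\beta-\alpha_i.\tag{8}$$
This recursion says that $-d$ is the energy function of the affine crystal of $X$. In particular $d=j$ on the crystal of $V_j$.

If $\varrho=1$, then $\hat\beta$ is a positive root of height less than $h$. If $\varrho=2$, the roots orthogonal to $p+p'$ form a system $\{\pm\epsilon_i\pm\epsilon_j\}$ of type $D_l$, which we order compatibly with $\mathfrak g$. The $2l$ pairs with this sum have $\beta=\pm2\epsilon_i$, and their $\hat\beta$ are
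$$2\epsilon_1,\dots,2\epsilon_{l-1},\ 2\mathbf d-2\epsilon_1\quad(d\text{ even}),\qquad \mathbf d-2\epsilon_2,\dots,\mathbf d-2\epsilon_l,\ \mathbf d+2\epsilon_l\quad(d\text{ odd}).\tag{9}$$
Indeed, each listed element is a sum of two positive roots. None can be lowered, since $p+p'$ has multiplicities $l-1,l,1$ in $V_0,V_1,V_2$, which gives $\sum d=l+2$.

The *defect* of a pair is $e(p,p')=h|\omega|^2-\mathrm{ht}\,\hat\beta$. A *ground pair* consists of two consecutive steps of a path in $P_1$.

**Lemma 2.1.** *The defect is non-negative, and vanishes exactly on ground pairs.*

*Proof.* In types $A$ and $D$ this can be read from the description above. For $E_6$ we have $h|\omega|^2=16$. Take a pair of maximal height, and a node $i$ at which $\hat\beta$ has coefficient $n_i<a_i$. Adding another simple root to $\hat\beta$ preserves its minimality. So $-p$ and $p'$ are dominant for the subalgebra obtained by deleting $i$. With $\rho_i$ its Weyl vector,
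$$\mathrm{ht}\,\hat\beta=hn_i/a_i+(\rho_i,p'-p).$$
The last term is at most $|\omega|^2$ times the largest Coxeter number of a factor. For $A_5A_1$ and $A_2^3$ the height is thus at most 14 and 12. For $a_i=1$ it is 16, and these are precisely the ground pairs. ∎

For $r\in P_{k-1}$ and $\lambda\in P_k$, let $\varpi\in P_1$ satisfy $\lambda\in r+\varpi+Q$. Let $\chi_{r,\lambda}(\tau)$ be the character of the multiplicity space of the affine module $\lambda$ in $r\otimes\varpi$. The central charge is
$$\mathbf c=\mathrm{rank}(\mathfrak g)\Big(1-\frac{h(h+1)}{m(m-1)}\Big).$$
Put $g_k(\lambda)=h_\lambda-(\rho,\lambda)/h$, and note that $g_1=0$. An *end of type $(r,\lambda)$* is an infinite path $\gamma$ starting at $\lambda$ with $\nu_j\in r+P_1$ for large $j$. Its weight is
$$\mathrm{wt}(\gamma)=\frac1h\sum_{j\ge1}j\,e(p_j,p_{j+1})+g_{k-1}(r)-g_k(\lambda).$$
Ends which are infinite to the left and finish at $\lambda$ are defined symmetrically.

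The crystals of $X$ and $\bar X$ are perfect of level one. By the path theorem [KMN, Ma], ends of either kind label the highest weight vectors of type $\lambda$ in $r\otimes\varpi$. Summation by parts in the weight formula of that theorem identifies $\sum j\,e$ with the principal degree. Hence
$$\chi_{r,\lambda}(\tau)=\sum_\gamma e^{2\pi i\tau(\mathrm{wt}(\gamma)-\mathbf c/24)}.\tag{10}$$

## 3 Uniform bounds for the fusion hierarchy

**Lemma 3.1.** *For $1\le s\le m$, $W^b_{a,s}$ is holomorphic in the strip $-2\pi/h<y<\pi+2\pi/h$.*

*Proof.* It suffices to show, for generic $q$, that the pole of $R^b_{a,s}$ at $(s+j)\delta$ has order at most $(A_j)_{ab}$. (For classical types see also [OS].) We may take $m$ large and irrational. By (K2), $(W^b_{\bar a,s})^{-1}$ is holomorphic for $|y|<(s+1)\pi/h$. Eq. (5) then gives the claim whenever $2s\ge h$.

For general $s$ take $s'$ large. Let $\iota$ be the injection in (K4), and $v$ the highest weight vector of $X_b$. Then
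$$R^b_{a,s'}(\theta+s'\delta)(\iota u\otimes v)=(1\otimes\iota)\,R^b_{a,s}(\theta+s\delta)(u\otimes v).$$
The vectors $u\otimes v$ generate the tensor product over $U_q(\mathfrak g)$. So the bound for $s'$ implies the bound for $s$. ∎

Let $(\Lambda_{a,s})$ be a joint eigenvalue of the $t_{a,s}$ for any chain.

**Lemma 3.2.** *We have $\Lambda_{a,k+1}=0$ for all $a$.*

*Proof.* We first check that $Q_{a,k+1}=0$. At a minuscule node $b$, the weight $s\omega_b+\rho$ lies on a wall for $k<s<m$, so $Q_{b,s}=0$. Let $a$ be the $i$th node of a leg starting at $b$, branch node included. Then (K1) gives the Jacobi–Trudi formula $Q_{a,s}=\det(Q_{b,s+j'-j})_{j,j'\le i}$, whose first row vanishes for $s=k+1$. Only the adjoint node of $E_6$ remains. There the terms $j$ and $k+1-j$ in (K1) cancel.

Call $a$ *good* if $\Lambda_{a,s}=0$ for $k<s<m$ and $Q_{a,k}Q_{a,m}\ne0$. For the node 1, the last two numbers are roots of unity. Moreover, the quantum trace of $t_{1,s}$ against any endomorphism is a multiple of $\dim_qV(s\omega)$. So $t_{1,s}$ is negligible for $k<s<m$, and 1 is good.

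Let $a$ be a neighbour of a good node. The character relations at the good node show that $Q_{a,k}Q_{a,m}\ne0$. Also
$$\Lambda_{a,s}^+\Lambda_{a,s}^-=\Lambda_{a,s+1}\Lambda_{a,s-1}\qquad(k<s<m).$$
So these $\Lambda_{a,s}$ either all vanish identically or none does. In the second case the functions $\Lambda^+_{a,s+1}/\Lambda_{a,s}$, $k\le s<m$, are translates of one another. The first tends to zero at $+\infty$, which forces $Q_{a,m}=0$. This is a contradiction, so every node is good. ∎

Put $\mathsf s(x)=h/(4\pi\cosh(hx/2))$. This is the Poisson kernel of either side of a strip of width $2\pi/h$, seen from its centre, and it has mass $1/2$. For families indexed by $(a,s)$ with $1\le s\le k$, we use the supremum norm with weights $u_a\sin(\pi s/(k+1))$, where $u$ is the Perron–Frobenius vector of $A$. In this norm, half the sum over the neighbours of $a$, or over the neighbours of $s$, is a strict contraction.

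**Proposition 3.3.** *For real rapidities, $|\Lambda_{a,s}|\le C$ on $0\le y\le\pi$, for $1\le s\le k$.*

*Proof.* Fix $y$ and let $M_{a,s}=\sup_x\log^+|\Lambda_{a,s}(x+iy)|$, which is finite. We have $M_{a,0}=M_{a,k+1}=0$. By Lemma 3.1 and subharmonicity, $\log|\Lambda_{a,s}|\le\mathsf s*\log|\Lambda_{a,s}^+\Lambda_{a,s}^-|$. Eq. (6) gives
$$2M_{a,s}\le\log2+\max\Big(\sum_{a'\sim a}M_{a',s},\ M_{a,s+1}+M_{a,s-1}\Big).$$
Now take the weighted norm. ∎

## 4 Estimates for a single eigenvalue

In this section the chain has $L$ sites of types $X$ or $\bar X$, with $L$ large. The rapidities are real and at most one is non-zero. Let $\Lambda$ be an eigenvalue of $t$, extended to a joint eigenvalue. Put
$$D(x)=L/\cosh x,\qquad\Psi_j=\prod_a\Lambda_{a,1}^{(A_j)_{a1}}.$$
The $\Psi_j$ are uniformly bounded in the strip $0\le y\le\pi$. We have $\Psi_0=\Psi_h=1$ and $\Psi_1=\Lambda$, while $\Psi_{h-1}(\theta+i\pi)=\overline{\Lambda(\bar\theta)}$ by Eq. (7). By Eqs. (3) and (6),
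$$\Psi_j^+\Psi_j^-=\Psi_{j+1}\Psi_{j-1}+O(e^{-c_0D(x)})\qquad\Big(\frac\pi{2h}\le y\le\pi-\frac\pi{2h}\Big).\tag{11}$$

**Lemma 4.1.** *Suppose that $D=D(x)\ge C$, and that $|\Lambda(x'+i\pi/2)|\ge e^{-cD}$ for some $x'$ with $|x'-x|\le1$. Then*
$$\Lambda(\theta)\overline{\Lambda(\bar\theta)}=1+O(e^{-cD})$$
*on a disc of fixed radius about $x$. The same holds about $x+i\pi$, with reflection in that line.*

*Proof.* We use Cartan's minimum modulus theorem. If a bounded holomorphic function has modulus at least $e^{-K}$ at one point, with $K\ge1$, then it has modulus at least $e^{-CK}$ on a given compact set, outside discs of small total radius.

Apply this and Eq. (11) successively for $j=1,2,\dots$. Each $\Psi_j$ is then at least $e^{-CcD}$ in modulus somewhere near $x+i\pi/2$. If $c$ is small, there is therefore a circle about $x$, of radius between $\pi/4h$ and $\pi/2h$, on which all denominators in
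$$\Psi_1(\theta)\Psi_{h-1}(\theta+i\pi)=\prod_{j=1}^{h-1}\frac{\Psi_j^+\Psi_j^-}{\Psi_{j+1}\Psi_{j-1}}(\theta+j\delta)$$
exceed $e^{-c_0D/2}$. The product is $1+O(e^{-c_0D/2})$ on that circle. The left side is holomorphic, so the estimate holds inside it. For the other line replace $\Psi_j$ by $\Psi_{h-j}$. ∎

The function $\Lambda$ extends across both boundary lines and decays at most exponentially in $x$. So it obeys the Poisson–Jensen formula in the strip, with no singular term. We measure its negative part by
$$\mathcal E=1+L\sum_{\text{zeros}}\frac{\sin y}{\cosh x}+L\int_{\text{boundary}}\frac{\log^-|\Lambda|}{\cosh x}\,dx .$$
When all sites have type $X$, we also define the energy
$$E=-L\,\partial_y\log|\Lambda(iy)|\big|_{y=0}.$$

**Lemma 4.2.**

1. *We have $\int_{x-1}^{x+1}\log^-|\Lambda(x'+i\pi/2)|\,dx'\le C\mathcal E/D(x)$. If $D(x)\ge C\sqrt{\mathcal E}$, then Lemma 4.1 applies at $x$, and $|\Lambda'(x)/\Lambda(x)|\le C\mathcal E/D(x)$.*
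2. *On each compact subset of the open strip, $L\log|\Lambda|\le C-c\mathcal E$. Also $E\ge c\mathcal E-C$.*
3. *If $D(x_0)\ge C\mathcal E$, then $|\Lambda|\ge3/4$ on the part $|x|\le x_0$ of the closed strip. If $|\Lambda|\ge1/2$ on that part and $D(x_0)\ge C$, then $\mathcal E\le CD(x_0)$.*

*Proof.* The Green function of the strip is
$$\frac12\log\Big(1+\frac{2\sin y\sin y'}{\cosh(x-x')-\cos(y-y')}\Big).$$
Away from the diagonal, or averaged over a unit segment, it is at most $C\cosh x\,\sin y'/\cosh x'$. The same bound holds for its normal derivative away from the diagonal. The Poisson kernel satisfies these bounds without the factor $\sin y'$. This proves the integral bound in (1), and so Lemma 4.1 applies. That lemma excludes zeros near $x$ and controls the boundary values there, which gives the derivative bound.

By (1) and boundedness, $L\int\log^+|\Lambda|\,dx/\cosh x\le C\sqrt{\mathcal E}$ on the boundary. On compact sets the kernels are bounded below by multiples of the weights in $\mathcal E$. Hence $L\log|\Lambda|\le C\sqrt{\mathcal E}-c\mathcal E$.

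For $E$ we take the normal derivative at 0, where the kernel has a double pole. Since $R(0)=1$, each $t(\xi_j)$ is unitary. By continuity in the rapidities, $t(\theta)t(\bar\theta)^*-1$ vanishes to order at least $L-1$ at 0. It is bounded by $C^L$ on a fixed disc. So a small interval about 0 contributes only an exponentially small term, and (2) follows.

For the first part of (3), there are no zeros with $|x|\le x_0+1$. Those near the boundary are excluded by Lemma 4.1, and any other would contribute $cD(x_0)$ to $\mathcal E$. The kernel bounds now give the claim.

For the second part, apply Poisson–Jensen at $\pm x_0+i\pi/2$. It shows that the region $|x|\ge x_0$ contributes at most $CD(x_0)$ to $\mathcal E$. By Lemma 4.1 the rest contributes $O(1)$. ∎

Thus $\mathcal E$ and $\max(E,1)$ are comparable whenever either is at most $L$.

On the real line all crossings in $t$ are unitary, and their derivatives decay exponentially. Eq. (7) and the three lines theorem then give $c_1\in(0,1)$ such that
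$$\|\partial_{\xi_j}t(\theta)\|\le Ce^{-c_1|x-\xi_j|}\qquad(0\le y\le\pi).\tag{12}$$
By normality, the integrated form of this bound holds for any continuously chosen eigenvalue.

Put $\eta=c_1/10$, and call $\Lambda$ *low* if $E\le L^{\eta/3}$.

**Proposition 4.3.** *If $\Lambda$ is low, there are $\phi\in\frac{2\pi}h\mathbb Z$ and real numbers $\Delta,\bar\Delta=O(\mathcal E)$ such that*
$$\log\Lambda(\theta)=i\phi+\frac{2\pi i}L\big(\Delta e^\theta-\bar\Delta e^{-\theta}\big)+O\big(\mathcal EL^\eta D(x)^{-2}\big)\tag{13}$$
*on the part $D(x)\ge L^{2\eta}$ of the closed strip.*

*Proof.* In the region $D(x)\ge L^\eta$ there are no zeros. There the boundary values of $\log|\Lambda|$ and their derivatives are $O(e^{-cL^\eta})$. Omit these boundary values from the Poisson–Jensen factorisation, and call the result $\Phi$. Then $\Lambda/\Phi=1+O(e^{-cL^\eta})$ in the stated region.

The function $\log\Phi$ is holomorphic in $e^\theta$ on the annulus $D(x)>L^\eta$, and imaginary for real $e^\theta$. Expand the Blaschke factors and the Herglotz kernel, using $|\sin jy|\le j\sin y$. The coefficient of $e^{\pm j\theta}$ is $O(\mathcal EL^{-1}L^{(\eta-1)(j-1)})$. This gives Eq. (13) with some real $\phi$.

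Put $\Phi_j(\theta)=\prod_{i=1}^j\Phi(\theta+(j+1-2i)\delta)$. We claim that $\Psi_j-\Phi_j=O(e^{-cL^\eta})$ on compact subsets of the open strip. Eq. (11) gives the induction step on segments of the centre line, and the two constants theorem extends it to compact sets. So $\Phi_h=1+O(e^{-cL^\eta})$. The first order terms cancel in $\Phi_h$, whence $e^{ih\phi}=1+O(\mathcal EL^{\eta-2})$. ∎

Within the error of Eq. (13) we may, and do, fix $\Delta$ and $\bar\Delta$ by
$$\log\Lambda(0)=i\phi+2\pi i(\Delta-\bar\Delta)/L,\qquad E=2\pi(\Delta+\bar\Delta).\tag{14}$$

## 5 Labelling eigenvalues by paths

### 5.1 Continuity of eigenprojections

Eigenspaces of a matrix depending on several parameters can have monodromy. The following flatness condition excludes it.

**Lemma 5.1.** *Let $F_1,\dots,F_d$ be commuting unitary matrices depending rationally on $z\in\mathbb R^d$, with*
$$(z_j\partial_jF_i)F_j=(z_i\partial_iF_j)F_i .$$
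*Then their joint eigenprojections at generic $z$ extend to single-valued continuous functions on $\mathbb R^d$.*

*Proof.* Take a generic linear combination of the $F_j$, and make its first non-zero discriminant monomial by a sequence of blow-ups. On the resulting manifold the eigenprojections are locally analytic [PR]. The map to $\mathbb R^d$ is proper with connected fibres. It is enough to show that the projections are constant along arcs in a fibre. They then descend to a covering of $\mathbb R^d$, which is trivial.

Let $P\ne P'$ be two of them, with eigenvalues $\zeta_j,\zeta_j'$, and put $\epsilon_j=1-\zeta_j/\zeta_j'$. Write $P\,dP'=\sum a_j\,dz_j/z_j$. First order perturbation theory gives
$$P(z_j\partial_jF_i)P'=\zeta_i'\epsilon_ia_j,\qquad\text{so}\qquad|a_j|\le C|z_j|/|\epsilon|.$$
The hypothesis becomes $\epsilon_ia_j=\epsilon_ja_i$, that is, $a_j=\psi\epsilon_j$ for a matrix $\psi$. If $\epsilon\neq0$ on the arc, then $P\,dP'$ is a bounded combination of the $dz_j$, and we are done.

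Otherwise put $\Omega=\sum\log(\zeta_j'/\zeta_j)\,dz_j/z_j$. This form is closed, by the diagonal blocks of the hypothesis. Since $\psi\epsilon_j^2=O(z_j)$,
$$P\,dP'=\psi\,\Omega+O(dz).$$
Embed the arc as $\{r=0\}$ in a generic analytic surface with coordinates $(s,r)$. Near a generic point of the arc, $\Omega=d\mathcal Y$ with $\mathcal Y$ analytic and zero on the arc. So either $\mathcal Y=0$, or $\mathcal Y$ is a unit times a positive power of $r$. In both cases $\mathcal Y_s=O(r)\mathcal Y_r$.

Analyticity of $P'$ shows that $\psi\mathcal Y_r$ is bounded. Since $\partial_sz=O(r)$, we get $P\,\partial_sP'=O(r)$, as required. ∎

Now let all sites have type $X$, with $\xi_1\ge\dots\ge\xi_L$. Use the coordinates $z_j=e^{-h(\xi_j-\xi_{j+1})/m}$ on the cube $[0,1]^{L-1}$. The homogeneous chain is the corner $\mathbf 1$. Put $K_j=t(\xi_j)$.

Up to a continuous scalar, $K_1\cdots K_j$ is the operator $F_j$ that carries the first $j$ strands through the others by $R$-matrices and then round the cylinder. The Yang–Baxter equation gives the usual compatibility of these quantum Knizhnik–Zamolodchikov operators:
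$$F_i|_{z_j\to pz_j}\,F_j=F_j|_{z_i\to pz_i}\,F_i .$$
Differentiating at $p=1$ shows that Lemma 5.1 applies. The product $K_1\cdots K_L$ is a constant scalar, being a multiple of the full rotation.

As $z_j\to0$, the operator $t_{a,1}((\xi_j+\xi_{j+1})/2)$ tends to a phase times the loop around $\nu_j$. These loops separate the points of $P_k$. So on the face $z_j=0$ the eigenprojections commute with the height $\nu_j$, and at the corner $\mathbf 0$ they are sums of path projections.

For a path $\gamma$, let $P_\gamma(z)$ be the eigenprojection that contains $\gamma$ at $\mathbf 0$. Its rank is the number of paths that share it. We may therefore label the eigenvalues of the homogeneous chain bijectively by paths, so that $\Lambda_\gamma$ occurs on $P_\gamma(\mathbf 1)$. The operators $t(0)$ and $t'(0)$ are scalar on $P_\gamma(\mathbf 1)$, the latter being a limit of $(K_j-K_{j+1})/(\xi_j-\xi_{j+1})$. So $E(\gamma)$, $\Delta(\gamma)$ and $\bar\Delta(\gamma)$ do not depend on the choice of labelling.

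Write $e^{i\kappa_j(z)}$ for the value of $K_j$ on $P_\gamma(z)$, with the $\kappa_j$ continuous and all equal at $\mathbf 1$. Then $\sum\kappa_j$ is constant, and $\kappa_j=\kappa_{j+1}$ on the face $z_j=1$. At $\mathbf 0$ the crossings become braidings, and
$$\kappa_j(\mathbf 0)/2\pi\equiv(\tfrac12-j)|\omega|^2+h_{\nu_j}-h_{\nu_{j-1}}\pmod 1.\tag{15}$$

Let $\gamma'$ be $\gamma$ without its first step. On the face $z_1=0$, $t$ is $e^{-2\pi i|\omega|^2}$ times the direct sum of the transfer matrices of the shorter chains. There $P_\gamma$ commutes with $P_{\gamma'}$. Their product is non-zero at $\mathbf 0$, and hence on the whole face. So on this face the $\kappa_j$ of $\gamma$ and of $\gamma'$ agree up to one constant.

### 5.2 Two sites

**Proposition 5.2.** *For every path,*
$$\frac{\kappa_j(\mathbf 0)-\kappa_{j+1}(\mathbf 0)}{2\pi}=|\omega|^2+2h_{\nu_j}-h_{\nu_{j-1}}-h_{\nu_{j+1}}-d(p_j,p_{j+1}).$$

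*Proof.* By Eq. (15) this holds with some integer $d'$ in place of $d$. Write $\nu=\nu_{j-1}$ and $\nu''=\nu_{j+1}$, and put
$$u=md+(\nu+\rho,\beta),\qquad u'=md'+(\nu+\rho,\beta).$$
We must show that $u'=u$.

Work on the edge of the cube where only $z_j$ varies, with $x=\xi_j-\xi_{j+1}$. There $\kappa_j+\kappa_{j+1}$ is constant. On $\mathrm{Hom}(\nu'',\nu XX)$, the operator $K_j$ is a constant times $\sigma^1_{1,1}(x)K(x)$, where $K(x)=\Pi R(x)$ and $\Pi$ is a unitary involution. Continuity of $P_\gamma$ shows that our eigenvalue follows an analytic branch.

The argument of $\sigma^1_{1,1}$ increases by $\pi|\omega|^2(1-1/m)$ on $[0,\infty]$. With a suitable sign of $\Pi$, the eigenvalue of $K(x)$ is therefore
$$(-1)^{d'}e^{-iU(x)},\qquad U(0)=0,\quad U(\infty)=\pi(u'-\varrho)/m .$$
Its angular speed is an average of those of the coefficients in Eq. (1), and only $\mathsf P_0,\dots,\mathsf P_\varrho$ occur. For $\varrho=0$ this gives $u'=0=u$. For $\varrho=1$ both $u$ and $u'$ lie in $(0,m)$, so they agree.

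Let $\varrho=2$. Then $u,u'\in(0,2m)$, and $\mathsf P_2$ is the projection onto a single vector $v$. We consider all paths from $\nu$ to $\nu''$ together. Each is unchanged, *raised* $(u'=u+m)$ or *lowered* $(u'=u-m)$. A path is an eigenvector of $K(\infty)$ with eigenvalue $q^{2-(\nu+\rho,\beta)}$. This eigenvalue is simple unless $u=m$, and in that case every branch ending there has $u'=m$.

*Step 1: equally many paths are raised and lowered.* The determinant of $K(x)$ gives
$$\sum(u'-\varrho)=(m-2)\,\mathrm{rank}\,\mathsf P_1+(2m-2l)\,\mathrm{rank}\,\mathsf P_2 .$$
By Sect. 2.3, the same identity holds for $u$ if we sum over all pairs with a given sum $p+p'$ and replace ranks by weight multiplicities.

Take the Kac–Walton alternating sum of these identities. The multiplicities become the ranks. A pair with $\nu+\rho+p$ on a wall cancels against the pair obtained by reflecting $p'$ in that wall, since $u-\varrho$ is unchanged by Eq. (8). Only the paths remain, so $\sum u=\sum u'$.

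*Step 2: crossings of eigenvalues.* Under $\Pi$ and $\mathsf P_0$ the space splits into irreducible pieces of dimension at most two. Let $\mathcal V$ be the invariant subspace generated by $v$. Since $\mathsf P_0v=0$, each type of piece occurs at most once in $\mathcal V$.

For $0<x\le\infty$, the operator $\Pi(\mathsf P_0+f_2(1-\mathsf P_0))$ has disjoint simple spectra on the pieces of $\mathcal V$, and $v$ is cyclic for it. Hence $v$ is cyclic for its rank one perturbation $K(x)$. So eigenvalues on $\mathcal V$ never cross. It follows that
$$\text{two branches on }\mathcal V\text{ with opposite parity of }d'\text{ have values }u'\text{ at most }m\text{ apart.}\tag{16}$$

We claim that $\mathcal V^\perp$ consists of one-dimensional pieces with $u'=m$. On a two-dimensional piece, $K(\infty)$ would have determinant $q^2$. This would give two paths for which $\alpha=(\beta+\tilde\beta)/2$ is a root with $(\nu+\rho,\alpha)\equiv1$ mod $m$. Since $(p,\alpha)=-1$, the weight $\nu+\rho+p$ would lie on a wall, which is impossible.

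A one-dimensional piece has $u'=2$ or $u'=m$. In the first case it is spanned by a path orthogonal to $v$. In type $D$ there is no such path, since $v$ is the cup.

For $E_6$, the overlap of a path with $v$ is the cubic invariant evaluated on the triangle $\nu\to\nu+p\to\nu''\to\nu$. If it vanishes, it vanishes for all three rotations of the triangle. By cyclicity of $v$, each of the three paths lies in its own $\mathcal V^\perp$, so it has $u\equiv0$ or $2$ mod $m$. These three residues add up to zero. As $m>6$, they all vanish, and the claim follows.

*Step 3.* Put $x_i=(\nu+\rho,\epsilon_i)$, so that $x_1>\dots>x_{l-1}>|x_l|$ and $x_1+x_2<m$. By Eq. (9) the values of $u$ are
$$2x_1,\dots,2x_{l-1},\ 2m-2x_1\quad(\text{even}),\qquad m-2x_2,\dots,m-2x_l,\ m+2x_l\quad(\text{odd}).$$
In each class at most one value exceeds $m$, and its excess is smaller than every value in the other class. By (16), a lowered path and a raised path cannot come from opposite classes. So if $u'\neq u$ for some path, then exactly one path is lowered and one is raised, both from the same class. Suppose that this class is odd; the other case is symmetric.

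Let $\mathsf n$ be the number of even paths minus the number of odd ones. Then $\mathrm{Tr}\,\Pi=\mathsf n+4$. Each wall adjacent to $\nu$ that excludes pairs excludes one even and one odd pair. Only $\beta=2\epsilon_{l-1}$ and $\beta=-2\epsilon_2$ can be excluded twice. Hence $\mathsf n\ge0$, unless both $\pm2\epsilon_1$ are excluded, in which case $\mathsf n\ge-1$.

On the other hand, $\mathcal V$ contributes at most 1 to $\mathrm{Tr}\,\Pi$. By Step 2, positive contributions from $\mathcal V^\perp$ come only from even paths with $u=m$, which have $\beta=\pm2\epsilon_1$. So $\mathrm{Tr}\,\Pi\le3$ in the first case and $\mathrm{Tr}\,\Pi\le1$ in the second. Both are contradictions. ∎

## 6 Removing a site

Let $\Lambda_\gamma$ be low, and take $\phi\in\frac{2\pi}h\mathbb Z$ nearest to the common value $\kappa_j(\mathbf 1)$. Define
$$w_j=\frac{\kappa_j(\mathbf 0)-\phi}{2\pi}-g_k(\nu_j)+g_k(\nu_{j-1}).$$
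Eqs. (14) and (15), Proposition 5.2 and the constancy of $\sum\kappa_j$ give
$$w_j\in\tfrac1h\mathbb Z,\qquad w_j-w_{j+1}=\tfrac1he(p_j,p_{j+1}),\qquad\Delta-\bar\Delta=\sum_jw_j+g_k(\mu)-g_k(\lambda).\tag{17}$$
The $w_j$ are non-increasing, by Lemma 2.1, and their sum is $o(L)$. Therefore $w_1\ge0\ge w_L$.

**Lemma 6.1.** *Let $\gamma'$ be $\gamma$ without its first step. Suppose that $E(\gamma)$ or $E(\gamma')$ is at most $K$, where $1\le K\le2L^{\eta/4}$ and $L$ is large. Then both are at most $CK$, the $w_j$ agree on the common steps, and*
$$\bar\Delta(\gamma)-\bar\Delta(\gamma')=O(L^{-2\eta/3}).$$
*The same holds for the last step, with $\Delta$ in place of $\bar\Delta$.*

*Proof.* Move $\xi_1=\xi$ from 0 to $\infty$, keeping the other rapidities at 0. Choose an eigenvalue on $P_\gamma$ continuously, ending on $P_\gamma P_{\gamma'}$.

At two values of $\xi$ where it is low, compare Eq. (13) at the point $x<0$ with $D(x)=L^{2\eta}$. By Eq. (12) the two values of $\Lambda$ differ there by $O(L^{-8\eta})$. Hence the two values of $\bar\Delta$ differ by $O(L^{-2\eta/3})$.

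It remains to show that $E\le CK$ throughout. Then $\phi$ is constant during the motion, and the statement about the $w_j$ follows from Sect. 5.1. Let $D_0=C_1K$ with $C_1$ large, and define $\xi_0>0$ by $D(\xi_0)=D_0$.

*The outer range.* Suppose that $E\le D_0$ at one point of $[\xi_0,\infty]$. Let $x_0$ be $\xi_0$ minus a large constant. By Lemma 4.2(3), $|\Lambda|\ge3/4$ for $|x|\le x_0$ at that point. By Eq. (12), $|\Lambda|\ge1/2$ there for all $\xi\ge\xi_0$. Lemma 4.2(3) now gives $E\le CD_0$ on the whole range.

*The inner range.* Let $1\le K'\le\min(cD_0^2,L^{\eta/3})$, and suppose that $E\le K'$ on an interval in $[0,\xi_0]$. By Lemma 4.2(1), $\Lambda$ has no zero on $[0,\xi]$, and its argument varies there by $O(K'/D_0)$. So $\kappa_1-\kappa_2$ oscillates by $O(K'/D_0)$ on the interval.

Since $L\kappa_2+(\kappa_1-\kappa_2)$ is constant, the same bound holds for $\Delta-\bar\Delta$. Thus $E$ oscillates by $O(K'/D_0)+o(1)$. By continuity, if $E\le K'/2$ at one point of $[0,\xi_0]$, then $E\le K'$ on the whole range.

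Starting from $\xi=0$, use the inner range with $K'=2K$ and then the outer range. Starting from $\xi=\infty$, use the outer range and then the inner range with $K'=2CD_0$. ∎

For $L\in2h\mathbb Z$, $r\in P_{k-1}$ and $\varpi\in P_1$, consider the closed path in $r+P_1$ that starts at $r+\varpi$. Define $\varepsilon_{r,\varpi}(L)$ by writing its energy as
$$4\pi\big(g_{k-1}(r)-g_k(r+\varpi)-\mathbf c/24+\varepsilon_{r,\varpi}(L)\big).$$
For other $L$ use a nearest multiple of $2h$. By Lemma 4.2(2), $\varepsilon_{r,\varpi}\ge-C$.

If $\mu-\lambda\in L\omega+Q$ and $L$ is large, an initial end $\gamma_+$ of type $(r,\lambda)$ and a final end $\gamma_-$ of type $(r,\mu)$ join to a path $\gamma_+\gamma_-$ of length $L$.

**Proposition 6.2.**

1. *Every path with $E\le L^{\eta/4}$ has the form $\gamma_+\gamma_-$, with $\mathrm{wt}(\gamma_+)+\mathrm{wt}(\gamma_-)\le C\max(E,1)$.*
2. *Fix $\gamma_\pm$, and let $\lambda\in r+\varpi+Q$. Suppose that $\varepsilon_{r,\varpi}(L)\to\varepsilon$ along a sequence. If $\varepsilon=\infty$, then $E(\gamma_+\gamma_-)\to\infty$. Otherwise $e^{i\phi}=e^{2\pi i(\lambda-r,\omega)}$ for large $L$, and*
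$$\Delta\to\mathrm{wt}(\gamma_+)-\mathbf c/24+\varepsilon,\qquad\bar\Delta\to\mathrm{wt}(\gamma_-)-\mathbf c/24+\varepsilon.$$

*Proof.* Remove the first $J$ steps, where $J\le CL^{\eta/4}$. By Lemma 6.1 and Eq. (17), $\bar\Delta$ changes by $o(1)$, while $\Delta+g_k(\text{initial height})$ drops by $w_1+\dots+w_J+o(1)$. Each $w_j$ is non-negative at the moment it is removed. So the energy stays below $E+C$, and the lemma continues to apply.

The energy also stays above $-C$. Hence $\sum_{j\le J}w_j\le C\max(E,1)$, and $w_J=0$ for some $J\le C\max(E,1)$. The same argument applies at the other end. All pairs in between are then ground pairs, so the heights there lie in $r+P_1$ for some $r\in P_{k-1}$. Since $h\sum_{j\le J}w_j=\sum_{j<J}j\,e(p_j,p_{j+1})$, this proves (1).

For (2), removing boundedly many steps turns $\gamma_+\gamma_-$ into a closed path in $r+P_1$ starting at $r+\varpi$. The path defining $\varepsilon_{r,\varpi}(L)$ can be reduced to the same one. Lemma 6.1 applies in both directions, and the computation above gives the limits. The value of $\phi$ follows from Eq. (15) at a step where $w_j=0$. ∎

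## 7 The scaling limit

### 7.1 An eigenvalue of bounded energy

**Proposition 7.1.** *For large $L\in2h\mathbb Z$, some eigenvalue on $\mathcal H^L_{00}$ has $E\le C$. Hence $\min\varepsilon_{r,\varpi}(L)\le C$.*

*Proof.* We deform through chains with imaginary rapidities $|\xi_j|\le\pi/2$. Their eigenvalues are holomorphic near the strip $|y-\pi/2|\le\pi/h$, by Lemma 3.1. On the centre line consider the equations
$$\varphi_{a,s}=\mathsf s*\log\big(e^{\sum_{a'\sim a}\varphi_{a',s}}+B_{a,s}\,e^{\varphi_{a,s+1}+\varphi_{a,s-1}}\big),\qquad1\le s\le k.\tag{18}$$
Here $B_{a,1}=B_a$, $B_{a,k}=0$, the other $B_{a,s}$ are 1, and $\varphi_{a,0}=\varphi_{a,k+1}=0$.

When $0\le B_a\le1$, the right side is a contraction on real bounded functions in the weighted norm. Its fixed point is non-negative and uniformly bounded. The map remains a contraction on a complex ball of fixed radius about that point, also after a small perturbation of $B_a$. So if $B_a-|B_a|=O(1/L)$, there is a locally unique solution. It depends continuously on $B_a$ and has $\mathrm{Re}\,\varphi\ge-C/L$.

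Along a deformation satisfying this condition, the property that $e^\varphi$ is a joint eigenvalue is closed. It is also open. Indeed, $\varphi$ extends boundedly to the closed strip above, so nearby joint eigenvalues have bounded logarithms there. These satisfy Eq. (18), by Eq. (6) and Lemma 3.2, and local uniqueness applies.

Start with pairs consisting of $X$ at $-i\pi/2$ and $\bar X$ at $i\pi/2$. Each pair contains the trivial module, so the quantum dimensions of the $Y_{a,s}$ form a joint eigenvalue. They are positive for $s\le k$ [Le, Gl], and hence equal $e^\varphi$. Move the two rapidities symmetrically to 0. By Eq. (3), $0\le B_a\le1$ throughout. If $X=\bar X$, we have reached the homogeneous chain.

For $E_6$, regard each $\bar X$ as a composition factor of two sites $X$ at $\pm4\delta$, and move these to 0. In type $A$, move $X_{j+1}$ to $\mp(j-1)\delta/2$. Regard it as a composition factor of $X$ and $X_j$ at $\pm(j+1)\delta/2$ and $\mp(j+1)\delta/2$, move these to 0, and repeat. Use each sign for half of the sites.

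During these moves a fixed proportion of the sites stays at 0, and the configuration is invariant under $\xi\mapsto-\xi$. Eq. (3) gives $|B_a|\le e^{-cD(x)}$ and $\arg B_a=O(D(x)^2/L)$. Thus $B_a-|B_a|=O(1/L)$.

We end with an eigenvalue satisfying $|\Lambda(i\pi/2)|\ge1-C/L$. Lemma 4.2 and Proposition 6.2 complete the proof. ∎

### 7.2 States of high energy

**Proposition 7.2.** *For each $s>0$, the homogeneous chain satisfies $\sum_\Lambda e^{-s\mathcal E}\le C_sL^C$.*

*Proof.* For even $L,L'$, consider $\sum_{\lambda,\mu}\mathrm{Tr}\,|t(x+i\pi/2)|^{L'}$ on the alternating chain $X\bar XX\bar X\cdots$ of length $L$, with all rapidities zero. Let $N(L,L')$ be its supremum over $|x|\le1$.

By Eq. (7), this is the torus diagram that alternates in both directions. By Eq. (5), a quarter turn gives $N(L,L')\le CN(L',L)$. Lemma 4.2(2) gives $\|t\|\le e^{C/L}$. Hence
$$N(2L,2L)\le CN(2L,L)\le C^2N(L,2L)\le C^3N(L,L).$$
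So $N(L',L')\le L'^{\,C}$ when $L'$ is a power of 2.

For such $L'\le L$, a quarter turn applied to the homogeneous chain now gives
$$\sum_\Lambda|\Lambda(x+i\pi/2)|^{L'}\le Ce^{CL/L'}L^C.$$
Average over $|x|\le1$. By Jensen's inequality and Lemma 4.2(1), each term is then at least $e^{-C\mathcal EL'/L}$. Choose $L'$ comparable to a small multiple of $sL$. ∎

### 7.3 The modular invariant

Let $H_L=-t(0)^{-1}\partial_yt(iy)|_{y=0}$. This is the self-adjoint nearest neighbour Hamiltonian of the homogeneous chain, and its eigenvalues are $E/L$.

**Theorem 7.3.** *Let $\mathfrak g$ have type $A$, $D$ or $E_6$, and let $k\ge2$.*

1. *Let $L\to\infty$ with $\mu-\lambda\in L\omega+Q$. The eigenvalues of $\frac L{2\pi}H_L$ on $\mathcal H^L_{\lambda\mu}$, in increasing order and with multiplicity, converge to those of $L_0+\bar L_0-\mathbf c/12$ on the coset module with character $\sum_{r\in P_{k-1}}\chi_{r,\lambda}\overline{\chi_{r,\mu}}$.*
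2. *Let $N\subset M$ be any braided subfactor for this system, with modular invariant $Z$. Fix $0<y<\pi$. Let $L,L'\to\infty$ in fixed residue classes modulo $h$, with $e^{iy}L'/L\to\tau$ in the upper half plane. Then*
$$\mathcal Z_{L,L'}(y)\ \longrightarrow\sum_{r\in P_{k-1}}\ \sum_{\mu-\lambda\in L\omega+Q}e^{2\pi iL'(\lambda-r,\omega)}\,Z_{\lambda,\mu}\,\chi_{r,\lambda}(\tau)\,\overline{\chi_{r,\mu}(\tau)} .$$

*Proof.* Pass to a subsequence on which all $\varepsilon_{r,\varpi}$ converge in $[-C,\infty]$. By Lemma 4.2(2), $|\Lambda(iy)|^{L'}\le Ce^{-c\mathcal E}$. By Proposition 7.2, the eigenvalues with $E>L^{\eta/4}$ contribute $o(1)$ to the trace. Proposition 6.2(1) gives a summable majorant for the rest. So Eqs. (10) and (13) and Proposition 6.2(2) yield
$$\mathrm{Tr}_{\mathcal H^L_{\lambda\mu}}t(iy)^{L'}\longrightarrow\sum_re^{2\pi iL'(\lambda-r,\omega)}\,e^{-4\pi\varepsilon_{r,\varpi}\mathrm{Im}\,\tau}\,\chi_{r,\lambda}(\tau)\overline{\chi_{r,\mu}(\tau)},\tag{19}$$
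where $\lambda\in r+\varpi+Q$. In view of Eq. (4) and Proposition 6.2, it remains to show that every limit $\varepsilon_{r,\varpi}$ is zero.

Take $L,L'\in2h\mathbb Z$ with $L'/L\to v\in(0,1]$, such that the limits exist for both sequences. A quarter turn gives
$$\overline{\mathrm{Tr}_{\mathcal H^{L'}_{00}}t(i\pi/2)^L}=\sum_{\lambda,\mu}S_{0,\lambda}S_{0,\mu}\,\mathrm{Tr}_{\mathcal H^L_{\lambda\mu}}t(i\pi/2)^{L'} .$$
The Kac–Peterson transformation law gives
$$\sum_{\lambda\in r+\varpi+Q}S_{0,\lambda}\,\chi_{r,\lambda}(iv)=S_{0,r}S_{0,\varpi}\,e^{\pi\mathbf c/12v}\big(1+O(e^{-c/v})\big),$$
with each $S$-matrix taken at its own level.

Let $\mathsf e_j-\pi\mathbf c/6$ be the finite limiting energies on $\mathcal H^{L'}_{00}$. Put $\pi_{r,\varpi}=S_{0,r}^2S_{0,\varpi}^2$, which is a strictly positive probability distribution. Applying Eq. (19) on both sides, we obtain
$$\sum_je^{-\mathsf e_j/v}=\big(1+O(e^{-c/v})\big)\sum_{r,\varpi}\pi_{r,\varpi}\,e^{-4\pi v\varepsilon_{r,\varpi}},\tag{20}$$
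with constants independent of the sequences.

First fix the sequence $L'$ and let $v$ vary. The right side of Eq. (20) is at most $1+O(v)$. It is bounded away from zero by Proposition 7.1. Letting $v\to0$ shows that exactly one $\mathsf e_j$ is zero and the others are positive. For a fixed small $v_0$ the left side is at most $3/2$. It is therefore $1+O(2^{-v_0/v})$ for $v\le v_0$, uniformly in the sequence $L'$.

Now fix the sequence $L$ instead. Eq. (20) becomes
$$\sum_{r,\varpi}\pi_{r,\varpi}\,e^{-4\pi v\varepsilon_{r,\varpi}}=1+O(e^{-c/v})\qquad(v\to0).$$
The constant term shows that every $\varepsilon_{r,\varpi}$ is finite. The coefficient of $v^2$ gives $\sum\pi_{r,\varpi}\varepsilon_{r,\varpi}^2=0$. ∎

**Corollary 7.4.** *Let $Z$ be a sufferable modular invariant of $SU(n)_k$, $Spin(2n)_k$ or $(E_6)_k$, with $k\ge2$. Then the coset modular invariant $\sum_r\sum_{\lambda-\mu\in Q}Z_{\lambda,\mu}\chi_{r,\lambda}\overline{\chi_{r,\mu}}$ is the scaling limit of an integrable face model on the nimrep graph of any subfactor realising $Z$.*

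**Remark 7.5.** The theorem concerns spectra and partition functions, and we make no claim about correlation functions. The case $E_7$ is not covered, chiefly because the square of the $\mathbf{56}$ has four summands while Proposition 5.2 uses at most three. The algebra $E_8$ has no minuscule representation.

## References

[BEK] J. Böckenhauer, D. E. Evans, Y. Kawahigashi, *On α-induction, chiral generators and modular invariants for subfactors*, Commun. Math. Phys. 208 (1999).

[BKL] M. Bischoff, Y. Kawahigashi, R. Longo, *Characterization of 2D rational local conformal nets and its boundary conditions: the maximal case*, Doc. Math. 20 (2015).

[BR] V. Bazhanov, N. Reshetikhin, *Restricted solid-on-solid models connected with simply laced algebras and conformal field theory*, J. Phys. A 23 (1990).

[Ca] J. Cardy, *Operator content of two-dimensional conformally invariant theories*, Nucl. Phys. B 270 (1986).

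[Ch1] V. Chari, *On the fermionic formula and the Kirillov–Reshetikhin conjecture*, IMRN (2001).

[Ch2] V. Chari, *Braid group actions and tensor products*, IMRN (2002).

[CP] V. Chari, A. Pressley, *Yangians, integrable quantum systems and Dorey's rule*, Commun. Math. Phys. 181 (1996).

[DGZ] G. Delius, M. Gould, Y.-Z. Zhang, *On the construction of trigonometric solutions of the Yang–Baxter equation*, Nucl. Phys. B 432 (1994).

[DJKMO] E. Date, M. Jimbo, A. Kuniba, T. Miwa, M. Okado, *Exactly solvable SOS models*, Nucl. Phys. B 290 (1987).

[DZ] P. Di Francesco, J.-B. Zuber, *SU(N) lattice integrable models associated with graphs*, Nucl. Phys. B 338 (1990).

[EP] D. E. Evans, P. R. Pinto, *Subfactor realisation of modular invariants*, Commun. Math. Phys. 237 (2003).

[FF] A. Ferdinand, M. Fisher, *Bounded and inhomogeneous Ising models I*, Phys. Rev. 185 (1969).

[FP] G. Feverati, P. Pearce, *Critical RSOS and minimal models: fermionic paths, Virasoro algebra and fields*, Nucl. Phys. B 663 (2003).

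[FR] E. Frenkel, N. Reshetikhin, *The q-characters of representations of quantum affine algebras and deformations of W-algebras*, Contemp. Math. 248 (1999).

[Gl] A.-S. Gleitz, *On the KNS conjecture in type E*, arXiv:1307.2738.

[HJ] D. Hernandez, M. Jimbo, *Asymptotic representations and Drinfeld rational fractions*, Compos. Math. 148 (2012).

[HKRW] I. Halacheva, J. Kamnitzer, L. Rybnikov, A. Weekes, *Crystals and monodromy of Bethe vectors*, Duke Math. J. 169 (2020).

[HR] L. Hilfiker, I. Runkel, *Existence and uniqueness of solutions to Y-systems and TBA equations*, Ann. Henri Poincaré 21 (2020).

[JMO] M. Jimbo, T. Miwa, M. Okado, *Solvable lattice models related to the vector representation of classical simple Lie algebras*, Commun. Math. Phys. 116 (1988).

[KH] A. King, L. Hardiman, *Modular invariants and NIM-reps*, arXiv:2603.20545.

[KMN] S.-J. Kang, M. Kashiwara, K. Misra, T. Miwa, T. Nakashima, A. Nakayashiki, *Affine crystals and vertex models*, Int. J. Mod. Phys. A 7, Suppl. 1A (1992).

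[Ko] K. Kozlowski, *On condensation properties of Bethe roots associated with the XXZ chain*, Commun. Math. Phys. 357 (2018).

[KP] A. Klümper, P. Pearce, *Conformal weights of RSOS lattice models and their fusion hierarchies*, Physica A 183 (1992).

[Le] C.-h. Lee, *Positivity and periodicity of Q-systems in the WZW fusion ring*, arXiv:1302.1467.

[Ma] P. Magyar, *Littelmann paths for the basic representation of an affine Lie algebra*, J. Algebra 305 (2006).

[Na] H. Nakajima, *t-analogs of q-characters of Kirillov–Reshetikhin modules of quantum affine algebras*, Represent. Theory 7 (2003).

[OS] S.-j. Oh, T. Scrimshaw, *Denominators of R-matrices, higher Dorey's rules and a generalization of T-systems for quantum affine algebras*, arXiv:2510.10874.

[Pa] V. Pasquier, *Lattice derivation of modular invariant partition functions on the torus*, J. Phys. A 20 (1987).

[PR] A. Parusiński, G. Rond, *Multiparameter perturbation theory of matrices and linear operators*, Trans. Amer. Math. Soc. 373 (2020).

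[Ta] T. S. Tavares, M. Sinha, L. Grans-Samuelsson, A. Roy, H. Saleur, *Integrable RG flows on topological defect lines in 2D conformal field theories*, arXiv:2408.08241.

[Tu] V. Turaev, *Quantum Invariants of Knots and 3-Manifolds*, de Gruyter (1994).

[We] H. Wenzl, *C\*-tensor categories from quantum groups*, J. Amer. Math. Soc. 11 (1998).
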